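\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{ex}[equation]{Example}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[The threshold for metric rectifiability]{The sharp threshold for the metric rectifiability of $\He$-regular surfaces}
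\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rectifiable hypersurfaces in the Heisenberg group $\He^n$ can be built either from $\He$-regular surfaces or from Lipschitz images of subsets of vertical hyperplanes. We show that the two notions differ for every $n\ge1$: there is an $\He$-regular entire intrinsic Lipschitz graph which meets every such Lipschitz image in a null set.

We also determine how much regularity restores metric rectifiability. Di Donato, F\"assler and Orponen proved that a H\"older continuous horizontal normal is enough. Among logarithmic moduli of continuity for the normal, we find a necessary and sufficient Dini type condition. For the modulus $\log(1/r)^{-\theta}$ it reads $\theta>2$ in $\He^1$, and $\theta>3/4$ in $\He^n$, $n\ge2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We compare two definitions of rectifiable sets of codimension one in the Heisenberg group $\He^n=\R^{2n}\times\R$. The group law is
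\[
(z,t)\cdot(z',t')=\big(z+z',\,t+t'+\tfrac12\Omega(z,z')\big),\qquad \Omega((x,y),(x',y'))=x\cdot y'-y\cdot x',
\]
and metric notions refer to the Carnot--Carath\'eodory distance $d$. Let $\He^0$ be the real line with $d(t,t')=|t-t'|^{1/2}$. Every \emph{vertical hyperplane}, that is, every hyperplane containing the $t$-axis, is then bilipschitz equivalent to
\[
G:=\R\times\He^{n-1}
\]
with the sum metric. For $n=1$ this is the parabolic plane.

In Euclidean space, $C^1$ surfaces, Lipschitz graphs and Lipschitz images all generate the same rectifiable sets. The first two have counterparts in $\He^n$, due to Franchi, Serapioni and Serra Cassano \cite{FSS1,FSS2}. An \emph{$\He$-regular surface} is locally the zero set of a function $f$ with continuous non-vanishing horizontal gradient $\nabla_\He f$. Its \emph{horizontal normal} is $\nu=\nabla_\He f/|\nabla_\He f|$. \emph{Intrinsic Lipschitz graphs} (iLGs) are recalled in Section \ref{ss:criterion}. These two classes generate the same rectifiable sets \cite{FSS3}. The third approach was proposed by Pauls \cite{Pa}.

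\begin{definition}
A set $E\subset\He^n$ is \emph{Lipschitz image (LI) rectifiable} if it is covered, up to an $\calH^{2n+1}$ null set, by countably many sets $f(K)$, where $K\subset G$ and $f\colon K\to\He^n$ is Lipschitz. It is \emph{bilipschitz rectifiable} if the maps can be taken bilipschitz. It is \emph{purely LI unrectifiable} if $\calH^{2n+1}(E\cap f(K))=0$ for all such $K$ and Lipschitz $f$.
\end{definition}

Are $\He$-regular surfaces, or equivalently iLGs, LI rectifiable? Cole and Pauls \cite{CP} proved this for Euclidean $C^1$ surfaces in $\He^1$. Bigolin and Vittone \cite{BV} made their parametrisations bilipschitz. They also found an $\He$-regular surface with a point near which there is no bilipschitz chart defined on an \emph{open} set. Antonelli and Le Donne \cite{ALD} gave a positive answer for $C^\infty$ hypersurfaces in $\He^n$, $n\ge2$. They gave a negative one in another Carnot group, where the obstruction is the variety of the tangent groups; no such obstruction exists in $\He^n$. The strongest positive result that we know of is the following, from \cite{DFO}.

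\begin{thm}[Di Donato--F\"assler--Orponen]\label{t:DFO}
An $\He$-regular surface in $\He^n$ whose horizontal normal is locally H\"older continuous is bilipschitz rectifiable.
\end{thm}

The general case was left as a question in \cite{DFO}. The answer is negative.

\begin{thm}\label{t:no}
For every $n\ge1$ there is an entire iLG in $\He^n$ which is an $\He$-regular surface and is purely LI unrectifiable.
\end{thm}

The transition between Theorems \ref{t:DFO} and \ref{t:no} takes place on a logarithmic scale, and we locate it exactly.

\begin{definition}
A non-decreasing function $\omega\colon(0,\infty)\to(0,\infty)$ is a \emph{logarithmic modulus} if there are $0<c_1\le c_2<1$ with $c_1\omega(r)\le\omega(r^2)\le c_2\omega(r)$ for all small $r$. An $\He$-regular surface $S$ is a \emph{$C^{1,\omega}_\He$-surface} if locally on $S$ one has $|\nu(p)-\nu(p')|\le H\omega(d(p,p'))$ for some constant $H$.
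\end{definition}

Our main result is this.

\begin{thm}\label{t:sharp}
Let $\omega$ be a logarithmic modulus. Put $e_1=1/5$, and $e_n=2/5$ for $n\ge2$. Consider the condition
\begin{equation}\label{Dini}
\int_0^{1/2}\Big(\frac{\omega(r)^2}{\log(1/r)}\Big)^{e_n}\,\frac{dr}{r}<\infty.
\end{equation}
\begin{itemize}
\item[(a)] If \eqref{Dini} holds, every $C^{1,\omega}_\He$-surface in $\He^n$ is bilipschitz rectifiable.
\item[(b)] If \eqref{Dini} fails, some entire iLG in $\He^n$ is a $C^{1,\omega}_\He$-surface and is purely LI unrectifiable.
\end{itemize}
\end{thm}

Part (a) contains Theorem \ref{t:DFO}, and part (b) contains Theorem \ref{t:no}. For powers of the logarithm we get:

\begin{cor}
Let $\omega(r)=\log(2+1/r)^{-\theta}$, $\theta>0$. All $C^{1,\omega}_\He$-surfaces in $\He^n$ are LI rectifiable if and only if $\theta>2$ when $n=1$, and if and only if $\theta>3/4$ when $n\ge2$.
\end{cor}

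The quantitative form of Theorem \ref{t:DFO}, stated in \cite{DFO} for graphs of compactly supported functions, extends to the same range.

\begin{thm}\label{t:BP}
Assume \eqref{Dini}. Let $S\subset\He^n$ be a closed $C^{1,\omega}_\He$-surface which agrees with a vertical hyperplane outside a compact set. Then $S$ has big pieces of bilipschitz images of $G$. That is, there are $c,C>0$ such that for all $p\in S$ and $r>0$ there are a compact set $K\subset B(0,r)\subset G$ and a $C$-bilipschitz map $f\colon K\to S\cap B(p,r)$ with $\calH^{2n+1}(f(K))\ge cr^{2n+1}$.
\end{thm}

For $n\ge2$ the counterexamples are Euclidean $C^1$ hypersurfaces. So the theorem of Cole and Pauls does not extend to higher dimensions.

\begin{ex}\label{ex}
Let $n\ge2$ and $h(x)=\sum_{j\ge1}j^{-5/4}\,4^{-j}\cos(4^j\pi x)$. The $C^1$ hypersurface $\{x_2=h(x_1)\}\subset\He^n$ is purely LI unrectifiable.
\end{ex}

We do not study the opposite implication, from Lipschitz images to iLGs. See \cite{Or} for a result in that direction.

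\subsection{A criterion for finding bilipschitz pieces}\label{ss:criterion}
The positive results come from a criterion that does not mention normals. Put $m=n-1$ and $N=\He^m$. Single out a pair $(\xi,s)$ of conjugate horizontal coordinates, and add $\xi s/2$ to $t$. Then $\He^n$ becomes $\R\times\R\times N$ with the product
\[
(\xi,s,w)\cdot(\xi',s',w')=(\xi+\xi',\,s+s',\,ww'Z^{\xi s'}),\qquad Z^a:=(0,a)\in N.
\]
We use these coordinates from now on. Points of $G$ are written $q=(s,w)$, with $w=(z,t)$. For $m=0$ the variable $z$ is absent.

The \emph{intrinsic graph} of $\varphi\colon U\subset G\to\R$ is the image of $\Phi(q):=(\varphi(q),q)$. It is \emph{entire} if $U=G$. The function is \emph{$L$-intrinsic Lipschitz}, and its graph is an iLG, if
\[
|\varphi(q)-\varphi(q')|\le L\,d_\varphi(q,q'),\qquad d_\varphi(q,q'):=|s-s'|+d\big(wZ^{\varphi(q)(s'-s)},w'\big).
\]
In this case $d(\Phi(q),\Phi(q'))\sim_L d_\varphi(q,q')$. Entire iLGs are Ahlfors regular, with $\calH^{2n+1}(\Phi(E))\sim_L|E|$, see \cite{FSS3,FS}. Every iLG lies in an entire one, with control on the constant \cite[Theorem 27]{NY1}.

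We measure flatness one slice $\{s=\mathrm{const}\}$ at a time:
\[
\beta_j(s,w)=\beta_j[\varphi](s,w):=2^{j}\inf_A\fint_{B(w,2^{-j})}|\varphi(s,\cdot)-A|.
\]
Here $A$ runs over the affine functions of $z$, so over the constants if $m=0$. Call a positive sequence $(\mu_j)_{j\ge1}$ \emph{regular} if it decreases to $0$, $\mu_{j+1}/\mu_j\to1$, and $\mu_{2j}\gtrsim\mu_j$. Write $U_R=(-R,R)\times B(0,R)\subset G$.

\begin{thm}\label{t:crit}
Let $(\mu_j)$ be regular with $\sum_j\mu_j^{4/5}<\infty$. Let $\varphi\in C_c(U_3)$ be $L$-intrinsic Lipschitz on $U_2$, with $|\varphi|\le H$ and
\begin{equation}\label{hyp}
\|\beta_k\|_{L^\infty(G)}\le Hk^{1/2}\mu_k,\qquad \sum_{j=k}^{2k}\|\beta_j\|_{L^2(G)}^2\le Hk\mu_k^2,\qquad k\ge1.
\end{equation}
Then there are a compact set $K\subset U_1$ with $|K|\ge c$ and a $C$-bilipschitz map $K\to\Phi(U_2)$. The constant $C$ depends only on $n$ and $L$, while $c>0$ also depends on $H$ and $(\mu_j)$.
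\end{thm}

Here is an informal explanation of the exponent $4/5$. A ripple of wavelength $r$ and height $ar$ distorts the characteristic flow of the graph at the rate $a/r$. Following the flow for a time $T$ creates a distortion $\eta=aT/r$. Restarting it costs a gap of length $\eta^{1/2}r$, which is a fraction $a\eta^{-1/2}$ of the time. Distortions at different scales are almost orthogonal. So one needs $\sum\eta_j^2<\infty$ and $\sum a_j\eta_j^{-1/2}<\infty$, and this can be arranged exactly when $\sum a_j^{4/5}<\infty$.

Several ideas are taken from earlier work. Parametrising along characteristic curves goes back to \cite{CP,BV}. Absorbing errors in the gaps of a fat Cantor set is the method of Le Donne and Young \cite{LDY} and of \cite{DFO}. To check \eqref{hyp} we use the square function estimates of F\"assler and Orponen \cite{FO} and of Chousionis, Li and Young \cite{CLY}. Our surface in $\He^1$ is a variant of the bumpy surfaces of Naor and Young \cite{NY2}, and the stretch and shear maps in Section \ref{ss:one} are used as in that paper.

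Theorem \ref{t:crit} is proved in Section \ref{s:crit} and Appendix \ref{a:comp}. Theorems \ref{t:sharp}(a) and \ref{t:BP} are deduced in Section \ref{s:pos}, with the help of Appendix \ref{a:vert}. Theorem \ref{t:sharp}(b) is proved in Section \ref{s:high} for $n\ge2$ and in Section \ref{s:low} for $n=1$.

\subsection{Notations}
We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Lebesgue measure is $|\cdot|$, and $\Delta^k_\delta$ is the $k$th forward difference with step $\delta$.

A logarithmic modulus satisfies $\omega(Cr)\lesssim\omega(r)$ and $\omega(r)\gtrsim\log(1/r)^{-C'}$ for small $r$. We associate to it a regular sequence with
\begin{equation}\label{mu}
\mu_j^4\sim\frac{\omega(2^{-j})^2}{j}\quad(n=1),\qquad \mu_j^2\sim\frac{\omega(2^{-j})^2}{j}\quad(n\ge2).
\end{equation}
To get one, impose equality for $j=2^l$ and interpolate $\log\mu_j$ linearly. Condition \eqref{Dini} then says that $\sum_j\mu_j^{4/5}<\infty$.

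\section{Proof of the criterion}\label{s:crit}

In this section $r_j=2^{-j}$, and implicit constants depend only on $n$ and $L$.

\subsection{Curves and contact maps}
On $N$ let $X_i=\partial_{x_i}-\frac{y_i}{2}\partial_t$ and $Y_i=\partial_{y_i}+\frac{x_i}{2}\partial_t$. Put $\nabla=(X_1,\dots,Y_m)$ and $\Theta=dt-\frac12\Omega(z,dz)$.

\begin{lemma}\label{l:curve}
Let $\varphi$ be $L$-intrinsic Lipschitz on $U$. Let $c=(z,t)\colon[s,s+\ell]\to N$ be a $C^1$ curve with $(\sigma,c(\sigma))\in U$ for all $\sigma$. If $|\dot z|\lesssim1$ and $|\Theta(\dot c)-\varphi(\sigma,c)|\lesssim\ell$, then $d_\varphi((s,c(s)),(\sigma,c(\sigma)))\lesssim\ell$ for all $\sigma\in[s,s+\ell]$.
\end{lemma}

\begin{proof}
Let $D$ be the maximum of the quantity to be bounded. Write
\[
c(s)^{-1}c(\sigma)Z^{-\varphi(s,c(s))(\sigma-s)}=(\zeta,\vartheta).
\]
Then $|\zeta|\lesssim\ell$ and $\dot\vartheta=\Theta(\dot c)-\varphi(s,c(s))+\frac12\Omega(\zeta,\dot\zeta)$, so $|\dot\vartheta|\lesssim\ell+D$. Hence $D\lesssim\ell+\sqrt{\ell(\ell+D)}$, which gives $D\lesssim\ell$.
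\end{proof}

For a smooth function $\psi$ on $N$, the vector field
\[
V_\psi=\psi\,\partial_t+\sum_{i=1}^m\big((Y_i\psi)X_i-(X_i\psi)Y_i\big)
\]
satisfies $\Theta(V_\psi)=\psi$ and $\mathcal L_{V_\psi}\Theta=(\partial_t\psi)\Theta$. Its flow therefore consists of \emph{contact} diffeomorphisms, meaning that they preserve $\ker\Theta$; compare \cite{KR}.

To treat all $m$ at once, set
\[
\kappa=1,\ \ \pr(z,t)=z,\ \ \partial=\nabla\quad\text{if }m\ge1,\qquad\quad \kappa=2,\ \ \pr(t)=t,\ \ \partial=\partial_t\quad\text{if }m=0.
\]
For a contact diffeomorphism $g$ let $Dg$ be the square matrix $\partial(\pr\circ g)$. Then $\partial(f\circ g)=(\partial f\circ g)Dg$. The metric $d^\kappa$ is a length metric, and $g$ acts by $Dg$ on the velocities of its rectifiable curves. The Jacobian of $g$ is comparable to $1$ wherever $|Dg-I|\le1/2$.

The next lemma expresses the almost orthogonality of the distortions. It is proved in Appendix \ref{a:comp}.

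\begin{lemma}\label{l:comp}
There is $\varepsilon_0=\varepsilon_0(m)\in(0,10^{-2})$ with the following property. Let $g_j$, $j>j_0$, be smooth contact diffeomorphisms of $N$, each equal to the identity outside a compact set. Let $\eta_j\colon N\to[0,\varepsilon_0]$ be measurable, and assume that at every $w\in N$
\begin{equation}\label{step}
d(g_j(w),w)\le r_j\eta_j^{1/2},\qquad r_j^{-\kappa}|\pr\circ g_j-\pr|+|Dg_j-I|+r_j^{\kappa}|\partial Dg_j|\le\eta_j.
\end{equation}
Put $h_{j_0}=\mathrm{id}$ and $h_j=g_j\circ h_{j-1}$. Then the set $E=\{u:|Dh_j(u)-I|\ge1/10\text{ for some }j\}$ has $|E|\lesssim\sum_j\|\eta_j\|_2^2$, and
\[
\tfrac12d(u,u')\le d(h_j(u),h_j(u'))\le2d(u,u'),\qquad u\in N\setminus E,\ u'\in N,\ j\ge j_0.
\]
\end{lemma}

\subsection{The approximating flows}
Let $\varphi$ be as in Theorem \ref{t:crit}. Put $\tau_j=\mu_j^{-3/5}$ and $b_j=\beta_{j-4}$. Since $\mu_j^{4/5}$ is decreasing and summable, $j\mu_j^{4/5}\to0$. Thus \eqref{hyp} gives
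\begin{equation}\label{small}
\tau_j\|b_j\|_\infty\to0,\qquad \sum_j\big(\tau_j^{-4/3}+\tau_j^2\|b_j\|_2^2\big)<\infty,
\end{equation}
at rates depending only on $H$ and $(\mu_j)$. We consider only $j\ge j_0$, where $j_0$ is large in terms of $n,L,H,(\mu_j)$. Let $T_j$ be the largest power of $2$ not exceeding $\tau_jr_j$. Then $T_{j+1}\le T_j\le1$ and $T_j\to0$.

Fix an even function $\rho\in C_c^\infty(B(0,1))$ on $N$ with integral $1$, and let $\rho_j$ be its $L^1$-normalised dilate to scale $r_j$. Set
\[
\varphi_j(s,w)=\int_N\varphi(s,v)\rho_j(v^{-1}w)\,dv.
\]
This convolution fixes affine functions of $z$, and left-invariant derivatives fall on the kernel. So if $A$ is optimal for $b_j(s,w)$, then
\begin{equation}\label{moll}
|\partial^k(\varphi_i(s,\cdot)-A)|\lesssim r_j^{1-\kappa k}\,b_j(s,w)\quad\text{on }B(w,8r_j),\qquad i\in\{j-1,j\},\ 0\le k\le3.
\end{equation}
Summing a telescoping series, and using the Lipschitz bound for the second estimate, we get
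\begin{equation}\label{moll2}
|\varphi-\varphi_{j-1}|\lesssim r_j/\tau_j\ \text{ on }G,\qquad |\nabla\varphi_j|\lesssim1\ \text{ on }U_{7/4}.
\end{equation}

Let $F^j_{s\to\sigma}\colon N\to N$ be the flow from time $s$ to time $\sigma$ of the time-dependent field $V_{\varphi_j(\sigma,\cdot)}$. If $F$ is the flow of $V_\psi$ and $v=V_\psi\pr$, then
\begin{equation}\label{lin}
\frac{d}{d\sigma}DF=(\partial v\circ F)\,DF.
\end{equation}
For $\psi\in\{\varphi_{j-1},\varphi_j\}$, \eqref{moll} gives
\begin{equation}\label{vel}
|\partial v|+r_j^\kappa|\partial^2v|\lesssim b_j(\sigma,w)/r_j\qquad\text{on }B(w,8r_j).
\end{equation}
In particular $|DF^j_{s\to\sigma}-I|\le1/2$ everywhere if $|s-\sigma|\le T_j$. Define
\[
\eta_j(s,w)=\frac1{r_j}\int_{s-T_j}^sb_j\big(\sigma,F^j_{s\to\sigma}(w)\big)\,d\sigma.
\]
By the Cauchy--Schwarz inequality and the bound on the Jacobians,
\begin{equation}\label{eta}
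\|\eta_j\|_\infty\le\tau_j\|b_j\|_\infty,\qquad\|\eta_j\|_2\lesssim\tau_j\|b_j\|_2.
\end{equation}

\begin{lemma}\label{l:step}
Let $s-T_j\le s_*\le s$, $w\in N$, and $g_j=F^j_{s_*\to s}\circ F^{j-1}_{s\to s_*}$. Then \eqref{step} holds at every point of $B(w,r_j)$, with $\eta_j$ replaced by the number $C\eta_j(s,w)$.
\end{lemma}

\begin{proof}
Write $r=r_j$, $\eta=\eta_j(s,w)$, $c(\sigma)=F^j_{s\to\sigma}(w)$ and $b(\sigma)=b_j(\sigma,c(\sigma))$. Let $c_1,c_2$ be integral curves of $V_{\psi_1},V_{\psi_2}$, where $\psi_1,\psi_2\in\{\varphi_{j-1},\varphi_j\}$. Write $c_1^{-1}c_2=(\zeta,\vartheta)$. With $J(X\psi,Y\psi)=(Y\psi,-X\psi)$, the group law gives
\begin{align*}
\dot\zeta&=J\nabla\psi_2(c_2)-J\nabla\psi_1(c_1),\\
\dot\vartheta&=\psi_2(c_2)-\psi_1(c_1)-\tfrac12\zeta\cdot\big(\nabla\psi_1(c_1)+\nabla\psi_2(c_2)\big).
\end{align*}
The right hand sides do not change if one affine function of $z$ is subtracted from both $\psi_1$ and $\psi_2$. By \eqref{moll}, $|\dot\zeta|\lesssim b$ and $|\dot\vartheta|\lesssim rb$ as long as both curves are within $8r$ of $c$. On $[s_*,s]$, then, $\zeta$ varies by $O(\eta r)$ and $\vartheta$ by $O(\eta r^2)$.

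Let $w'\in B(w,r)$. Take $c_1(\sigma)=F^{j-1}_{s\to\sigma}(w')$ and $c_2(\sigma)=F^j_{s_*\to\sigma}(c_1(s_*))$. Compare first $c_1$ and then $c_2$ with $c$. As $\eta$ is small, a continuity argument shows that both stay within $3r$ of $c$ on $[s_*,s]$. Now compare $c_1$ with $c_2$. They agree at time $s_*$, so $(w')^{-1}g_j(w')=(\zeta,\vartheta)$ with $|\zeta|\lesssim\eta r$ and $|\vartheta|\lesssim\eta r^2$. This gives the two bounds on the displacement.

Finally apply Gronwall's inequality to \eqref{lin} and to its $\partial$-derivative, along $c_1$ and $c_2$. By \eqref{vel}, both flows satisfy $|DF-I|+r^\kappa|\partial DF|\lesssim\eta$ at the relevant points. The chain rule gives the same for $g_j$.
\end{proof}

\subsection{Construction of the map}
For a parameter $\sigma_0\in[0,1]$, consider the nested grids $\calG_j=\sigma_0+T_j\Z$. The half-open intervals between consecutive points of $\calG_j$ are the \emph{$j$-intervals}. Let $s_j$ be the left endpoint of the $j$-interval containing $s$. Define
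\[
\chi^s_{j_0}=F^{j_0}_{s_{j_0}\to s},\qquad g^s_j=F^j_{s_j\to s}\circ F^{j-1}_{s\to s_j},\qquad\chi^s_j=g_j^s\circ\chi^s_{j-1}\quad(j>j_0).
\]
By induction $\chi_j^s=F^j_{s_j\to s}\circ\chi_{j-1}^{s_j}$. So $s\mapsto\chi_j^s(u)$ is an integral curve of $V_{\varphi_j}$ on every $j$-interval.

By Lemma \ref{l:step}, \eqref{small} and \eqref{eta}, the maps $g_j^s$ satisfy the hypotheses of Lemma \ref{l:comp} with the functions $C\eta_j(s,\cdot)$. In particular $\chi_j^s$ converges uniformly to a map $\chi^s$, and $d(\chi^s_{l-1}(u),\chi^s(u))<r_l$. We may therefore apply Lemma \ref{l:step} with $w=\chi^s(u)$ at every scale. With
\[
\varrho_i:=\frac{r_i}{\tau_i}+\sum_{l\ge i}r_l\,\eta_l^{1/2},
\]
this yields
\begin{equation}\label{tail}
d(\chi^s_{i-1}(u),\chi^s(u))\lesssim\varrho_i(s,\chi^s(u)),\qquad i>j_0.
\end{equation}
Since $j_0$ is large, $(s,\chi_j^s(u))\in U_{3/2}$ whenever $(s,u)\in U_1$.

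We discard two sets. First apply Lemma \ref{l:comp} for each $s$, and recall that $\chi^s_{j_0}$ is $2$-bilipschitz. We obtain a Borel set $K_1\subset U_1$ with $|U_1\setminus K_1|\lesssim\sum_{j>j_0}\|\eta_j\|_2^2$ such that
\begin{equation}\label{slice}
d(\chi_j^s(u),\chi_j^s(u'))\sim d(u,u'),\qquad(s,u)\in K_1,\ u'\in N,\ j\ge j_0.
\end{equation}
The same holds for $\chi^s$. Second, let
\[
\mathcal B=\{(s,w)\in U_2:\dist(s,\calG_i)\le\varrho_i(s,w)\text{ for some }i>j_0\}.
\]
The functions $\varrho_i$ do not depend on $\sigma_0$. So the average of $|\mathcal B|$ over $\sigma_0\in[0,1]$ is at most
\[
\sum_{i>j_0}\int_{U_2}\frac{2\varrho_i}{T_i}\lesssim\sum_{i>j_0}\Big(\tau_i^{-2}+\sum_{l\ge i}2^{i-l}\tau_i^{-1}\|\eta_l\|_2^{1/2}\Big)\lesssim\sum_{i>j_0}\big(\tau_i^{-4/3}+\|\eta_i\|_2^2\big),
\]
where we used $\tau^{-1}x^{1/2}\le\tau^{-4/3}+x^2$. Fix $\sigma_0$ for which $|\mathcal B|$ is at most its average.

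By \eqref{slice}, the points $(s,u)\in K_1$ with $(s,\chi^s(u))\in\mathcal B$ have measure $\lesssim|\mathcal B|$. By \eqref{small} and \eqref{eta}, the remaining points of $K_1$ fill at least half of $U_1$ if $j_0$ is large. Choose a compact set $K$ of such points, with $|K|\gtrsim T_{j_0}$, whose $s$-coordinates lie in a single $j_0$-interval.

\begin{proof}[Proof of Theorem \ref{t:crit}]
We show that $f(s,u)=\Phi(s,\chi^s(u))$ is bilipschitz on $K$. Let $(s,u),(s',u')\in K$ and $\ell=s'-s\ge0$. If $\ell=0$, use \eqref{slice}. Otherwise let $i>j_0$ be the first index such that $s$ and $s'$ lie in different $i$-intervals. A point of $\calG_i$ lies between them. Hence $\varrho_i\le\ell$ at both $(s,\chi^s(u))$ and $(s',\chi^{s'}(u'))$, and in particular $r_i/\tau_i\le\ell$. Put
\[
P=\Phi(s,\chi^s_{i-1}(u)),\qquad P'=\Phi(s,\chi^s_{i-1}(u')),\qquad P''=\Phi(s',\chi^{s'}_{i-1}(u')).
\]
By \eqref{tail}, $d(f(s,u),P)+d(f(s',u'),P'')\lesssim\ell$. The curve $\sigma\mapsto\chi^\sigma_{i-1}(u')$ is an integral curve of $V_{\varphi_{i-1}}$ on $[s,s']$. So \eqref{moll2} and Lemma \ref{l:curve} give $d(P',P'')\lesssim\ell$. Also $d(P,P')\sim d(u,u')$ by \eqref{slice}.

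Consequently $D:=d(f(s,u),f(s',u'))$ satisfies $D\lesssim\ell+d(u,u')$ and $d(u,u')\lesssim D+\ell$. Since also $\ell\le D$, we conclude that $D\sim\ell+d(u,u')$.
\end{proof}

\section{Surfaces whose normals satisfy the Dini condition}\label{s:pos}

\subsection{Preliminaries and reduction to unit scale}
Let $S$ be a $C^{1,\omega}_\He$-surface and $p_0\in S$. We use the implicit function theorem \cite[Theorem 6.5]{FSS1} together with \cite[Theorem 1.2]{ASV}. After an isometry, a neighbourhood of $p_0$ in $S$ is the intrinsic graph of a function $\varphi$ on an open set, and
\begin{equation}\label{diff}
\varphi(q')-\varphi(q)=\calD\varphi(q)(s'-s)+\nabla\varphi(q)\cdot(z'-z)+o(d_\varphi(q,q'))
\end{equation}
locally uniformly. The \emph{intrinsic gradient} $\nabla^\varphi\varphi=(\calD\varphi,\nabla\varphi)$ is continuous, and $\nu$ is parallel to $(-1,\nabla^\varphi\varphi)$. For smooth functions $\calD\varphi=\partial_s\varphi+\varphi\,\partial_t\varphi$.

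On a smaller neighbourhood $\varphi$ is intrinsic Lipschitz, and $\nabla^\varphi\varphi$ is bounded and has modulus $H\omega$. These bounds survive left translations and magnifications. So for all $p\in S$ near $p_0$ and all small $r$, the set $p^{-1}S$ dilated by $1/r$ contains the graph of an $L$-intrinsic Lipschitz function $\varphi\colon U_5\to\R$ with
\begin{equation}\label{unit}
\varphi(0)=0,\qquad|\nabla^\varphi\varphi|\le L,\qquad|\nabla^\varphi\varphi(q)-\nabla^\varphi\varphi(q')|\le H\omega(d_\varphi(q,q')).
\end{equation}
Here $L$ and $H$ do not depend on $p$ and $r$. Fix $\zeta\in C_c^\infty(U_3)$ with $\zeta=1$ on $U_2$. In this section implicit constants may depend on $n,L,H,\omega$.

\begin{proposition}\label{p:beta}
If $\varphi$ is as in \eqref{unit} and $(\mu_j)$ as in \eqref{mu}, then $\zeta\varphi$ satisfies \eqref{hyp}, with a constant depending only on $n,L,H,\omega$.
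\end{proposition}

\begin{proof}[Proof of Theorems \ref{t:sharp}(a) and \ref{t:BP}]
Apply Theorem \ref{t:crit} to $\zeta\varphi$ and undo the rescaling. We find that the conclusion of Theorem \ref{t:BP} holds, with uniform constants, for all $p\in S$ near $p_0$ and all small $r$.

In a small neighbourhood of $p_0$, choose a countable union of bilipschitz images contained in $S$ which has maximal measure. Its complement in that neighbourhood has no density points, and so it is null. This proves Theorem \ref{t:sharp}(a).

In the situation of Theorem \ref{t:BP}, compactness gives the conclusion for all $p\in S$ and $r\le r_0$. It then follows for $r\le R_0$, for any fixed $R_0$. If $R_0$ is large and $r>R_0$, then $S\cap B(p,r)$ contains a ball of the hyperplane with radius comparable to $r$.
\end{proof}

It remains to prove Proposition \ref{p:beta}. The numbers $\beta_j[\zeta\varphi]$ are bounded and have bounded support, so only large $k$ matter in \eqref{hyp}.

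\subsection{The case $n\ge2$}
The version of Dorronsoro's theorem in \cite[Theorem 1.3]{FO} implies that
\begin{equation}\label{dorr}
\sum_j\|\beta_j[f]\|_{L^2(N)}^2\lesssim\|\nabla f\|_{L^2(N)}^2
\end{equation}
for compactly supported Lipschitz functions $f$ on $N=\He^m$, $m\ge1$.

Fix $s$ and let $f=(\zeta\varphi)(s,\cdot)$. By \eqref{diff} and \eqref{unit}, $\nabla f$ has modulus of continuity $\lesssim\omega$. On a ball of radius $r\lesssim1$ there is thus an affine function $A$ with
\[
|f-A|+r|\nabla(f-A)|\lesssim r\omega(r).
\]
Hence $\beta_k[f]\lesssim\omega(2^{-k})\sim k^{1/2}\mu_k$. It also follows that the mollification $f_k$ of $f$ at scale $2^{-k}$ satisfies $|\nabla(f-f_k)|\lesssim\omega(2^{-k})$ and $|\nabla^2f_k|\lesssim2^k\omega(2^{-k})$. The last bound gives $\beta_j[f_k]\lesssim2^{k-j}\omega(2^{-k})$. Applying \eqref{dorr} to $f-f_k$, we get
\[
\sum_{j\ge k}\|\beta_j[f]\|_2^2\lesssim\omega(2^{-k})^2\sim k\mu_k^2.
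\]
Integration in $s$ proves \eqref{hyp}.

\subsection{The case $n=1$}\label{ss:one}
Write $V(q,R)=\Phi^{-1}(B(\Phi(q),R))$. The substitute for \eqref{dorr} is the following consequence of \cite{CLY}, which is derived in Appendix \ref{a:vert}.

\begin{lemma}\label{l:CLY}
If $n=1$ and $\varphi\colon G\to\R$ is $L$-intrinsic Lipschitz, then
\[
\sum_{2^{-j}\le R}\int_{V(q,R)}\beta_j^4\lesssim_LR^3,\qquad q\in G,\ R>0.
\]
\end{lemma}

Return to $\varphi$ as in \eqref{unit}. A \emph{characteristic} is a solution of $\dot\gamma=\varphi(s,\gamma)$. One passes through every point, by Peano's theorem. By Lemma \ref{l:curve} the curve $s\mapsto\Phi(s,\gamma(s))$ is Lipschitz, so \eqref{diff} gives $\ddot\gamma=\calD\varphi(s,\gamma)$.

We claim that for $(s,t)\in U_{9/2}$ and small $r$,
\begin{equation}\label{vert}
|\varphi(s,t+r^2)-\varphi(s,t)|\lesssim r\,\omega(r)^{1/2}.
\end{equation}
The argument is the usual comparison of characteristics, as in \cite{ASV,BCS}. Let $h=r\omega(r)^{-1/2}$, so that $r\le h\le r^{1/2}$. Take characteristics $\gamma_1,\gamma_2$ on $[s-h,s+h]$ through $(s,t)$ and $(s,t+r^2)$. Their minimum and maximum are again characteristics, so we may assume that $u=\gamma_2-\gamma_1\ge0$. By \eqref{unit}, $|\ddot u|\lesssim\omega(h)\lesssim\omega(r)$. Hence
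\[
0\le u(s\pm h)\le r^2\pm h\dot u(s)+Ch^2\omega(r),
\]
and \eqref{vert} follows. In particular $\beta_k[\varphi]\lesssim\omega(2^{-k})^{1/2}\sim k^{1/4}\mu_k$ on $U_4$.

Next fix $q_0=(s_0,t_0)\in U_4$ and a small $R=2^{-k}$. Put $\epsilon=\omega(R)$ and $c=\calD\varphi(q_0)$. Let $\Lambda$ be the left translation by $\Phi(q_0)^{-1}$, followed by the automorphism
\[
(\xi,s,t)\mapsto\big(\epsilon^{-1/2}(\xi-cs),\ \epsilon^{1/2}s,\ t-cs^2/2\big).
\]
Take $q,q'\in V(q_0,CR)$. Write $\ell=s'-s$ and $v=t'-t-\varphi(q)\ell-c\ell^2/2$. Then
\[
\Lambda(\Phi(q))^{-1}\Lambda(\Phi(q'))=\big(\epsilon^{-1/2}(\varphi(q')-\varphi(q)-c\ell),\ \epsilon^{1/2}\ell,\ v\big).
\]
Follow a characteristic from $q$ to a point $q''=(s',t'')$. Along it $|\ddot\gamma-c|\lesssim\epsilon$. Therefore $|\varphi(q'')-\varphi(q)-c\ell|\lesssim\epsilon|\ell|$ and $|t'-t''|\lesssim|v|+\epsilon\ell^2\lesssim R^2$. With \eqref{vert} this gives
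\[
\epsilon^{-1/2}|\varphi(q')-\varphi(q)-c\ell|\lesssim\epsilon^{1/2}|\ell|+|v|^{1/2}.
\]
So $\Lambda(\Phi(V(q_0,CR)))$ is an iLG with constant $\lesssim1$. It lies on the graph of an entire intrinsic Lipschitz function $\tilde\varphi$, with constant $\lesssim1$ and $\tilde\varphi(0)=0$.

On the $(s,t)$-plane, $\Lambda$ induces a map $\lambda$ which multiplies areas by $\epsilon^{1/2}$ and restricts to a translation on each vertical line. We have $\beta_j[\tilde\varphi]\circ\lambda=\epsilon^{-1/2}\beta_j[\varphi]$ on $V(q_0,R)$ for $j\ge k$. The set $\lambda(V(q_0,R))$ lies in the box $\{|s|\le\epsilon^{1/2}R,\ |t|\lesssim R^2\}$, on which $|\tilde\varphi|\lesssim R$. Each point of the box is therefore within $d_{\tilde\varphi}$-distance $2\epsilon^{1/2}R$ of one of the points $(0,i\epsilon R^2)$, where $i\in\Z$ and $|i|\lesssim1/\epsilon$. Apply Lemma \ref{l:CLY} around these points, and note that $R^2\le\epsilon^{1/2}R$. We get
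\[
\epsilon^{-3/2}\sum_{j\ge2k}\int_{V(q_0,R)}\beta_j[\varphi]^4\lesssim\epsilon^{-1}(\epsilon^{1/2}R)^3.
\]
Cover $U_4$ by $O(R^{-3})$ sets $V(q_0,R)$ and rename $k$. This gives
\[
\sum_{j\ge k}\int_{U_4}\beta_j[\varphi]^4\lesssim\omega(2^{-k})^2\sim k\mu_k^4.
\]
By the Cauchy--Schwarz inequality, $\sum_{j=k}^{2k}\int_{U_4}\beta_j[\varphi]^2\lesssim k\mu_k^2$. Finally, $\beta_j[\zeta\varphi]\lesssim(\beta_j[\varphi]+2^{-j})\mathbf 1_{U_4}$ for large $j$. This completes the proof of Proposition \ref{p:beta}.

\section{Unrectifiable surfaces in $\He^n$, $n\ge2$}\label{s:high}

\subsection{Preliminaries}\label{ss:prelim}
This subsection applies to all $n\ge1$. Assume that \eqref{Dini} fails, so that $\sum\mu_j^{4/5}=\infty$. Put $a_j=\mu_j(\sum_{i\le j}\mu_i^{4/5})^{-5/4}$. This sequence is regular, and by the Abel--Dini theorem
\begin{equation}\label{aj}
a_j=o(\mu_j),\qquad\sum_ja_j^{4/5}=\infty.
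\end{equation}
We group the indices into blocks $J_l=\{j:2^l\le j<2^{l+1}\}$ and write $\omega_l=\omega(2^{-2^l})$. These numbers eventually decay geometrically, and $\omega_{l+1}\gtrsim\omega_l$.

\begin{lemma}\label{l:mod}
Let $u_l$ be functions on a Euclidean space with $|u_l|\lesssim\omega_l$ and $\operatorname{Lip}(u_l)\le C^{2^l}$. Then $\sum_lu_l$ has modulus of continuity $\lesssim\omega$.
\end{lemma}

\begin{proof}
We may assume $C\ge2$. Given a small distance $r$, let $l$ be the largest index with $C^{2^l}\le r^{-1/2}$. The terms up to $l$ contribute $\lesssim r^{1/2}\lesssim\omega(r)$. The others contribute $\lesssim\omega_l\sim\omega(r)$.
\end{proof}

The next lemma is the only place where the divergence in \eqref{aj} is used. Its proof is a form of the classical estimate for the Marcinkiewicz integral, see \cite[Chapter I]{St}. Given $0<\epsilon\le1/4$, set
\begin{equation}\label{scales}
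r_j=\epsilon^j,\qquad T_j=a_j^{-3/5}r_j,\qquad\varrho_j=a_j^{1/5}r_j,\qquad\text{so that}\quad\varrho_j^2=T_ja_jr_j.
\end{equation}
For $K\subset\R^2$ write $K^u=\{s:(s,u)\in K\}$.

\begin{lemma}\label{l:select}
Let $K\subset\R^2$ be compact, $0<c<1/2$ and $\delta_j\to0$. Let $F_j\in L^2(\R^2)$ satisfy $\sum_jr_j^{-4}\|F_j\|_2^2<\infty$. Let $K_j$ be the set of $(s,u)\in K$ such that, for $u_i=u+i\delta_j$ and $i=0,1,2,3$,
\begin{itemize}
\item[(i)] $(s,u_i)\in K$ and $(s+T_j,u_i)\in K$;
\item[(ii)] $\int_s^{s+T_j}\dist(\sigma,K^{u_i})\,d\sigma\le c\varrho_j^2$;
\item[(iii)] $|F_j(s,u)|+|F_j(s+T_j,u)|\le c\varrho_j^2$.
\end{itemize}
Then $\liminf_j|K\setminus K_j|=0$.
\end{lemma}

\begin{proof}
Translations are continuous in $L^1$, so (i) fails on a subset of $K$ of measure $o(1)$. By Chebyshev's inequality, (iii) fails on a set of measure $\lesssim_ca_j^{-4/5}r_j^{-4}\|F_j\|_2^2$.

Put $\mathsf d(\sigma,u)=\dist(\sigma,K^u)$, and let $\mathsf d_j$ equal $\mathsf d$ where $\mathsf d\le\varrho_j$ and $0$ elsewhere. Let $B_j$ be the set of $(s,u)\in K$ with $\int_s^{s+T_j}\mathsf d(\sigma,u)\,d\sigma>c\varrho_j^2$. For such a point also $\int_s^{s+T_j}\mathsf d_j(\sigma,u)\,d\sigma\ge c\varrho_j^2$. Indeed, either $\mathsf d=\mathsf d_j$ on the whole interval, or the $1$-Lipschitz function $\mathsf d(\cdot,u)$ climbs from $0$ to $\varrho_j$ inside it. By Fubini's theorem,
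\[
\sum_ja_j^{4/5}|B_j|=\sum_j\frac{\varrho_j}{T_j}|B_j|\le\frac1c\int_{\R^2}\sum_j\frac{\mathsf d_j}{\varrho_j}\le\frac2c\,|\{\mathsf d\le\varrho_1\}|<\infty.
\]
Points which satisfy (i) but not (ii) lie in four translates of $B_j$. Altogether $|K\setminus K_j|\le o(1)+a_j^{-4/5}m_j$ with $\sum m_j<\infty$. By \eqref{aj}, $\liminf a_j^{-4/5}m_j=0$.
\end{proof}

\subsection{Reduction to a problem of Lusin type}
Now let $n\ge2$, and write $z=(x,y)\in\R^m\times\R^m$. For $h\in C^1(\R)$ with bounded derivative, let $\Gamma_h=\{\xi=h(x_1)\}$. This is an entire iLG and an $\He$-regular surface. It is a $C^{1,\omega}_\He$-surface if $h'$ has modulus $\lesssim\omega$.

\begin{proposition}\label{p:lusin}
If $\Gamma_h$ is not purely LI unrectifiable, then there is a compactly supported $v\in C^{1,1}(\R^2)$ such that $\partial_sv(s,x)=h(x)$ on a compact set of positive measure.
\end{proposition}

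A $C^1$ function $v$ with this property always exists, by Alberti's theorem \cite{Al}. The restriction comes from the second derivatives.

\begin{proof}
Let $f\colon K\to\Gamma_h$ be Lipschitz, where $K\subset G$ is compact and $\calH^{2n+1}(f(K))>0$. Since $n\ge2$, $G$ is a Carnot group. By Pansu's differentiability theorem and the area formula for maps on measurable sets \cite{Ma,Pa}, $f$ has an injective Pansu differential on a set of positive measure.

Consider a density point in this set. The differential maps the first layer of $G$, which has dimension $2n-1$, injectively into the hyperplane $\{\xi=cx_1\}$ of the first layer of $\He^n$. Here $c$ is the relevant value of $h'$. Hence it maps onto this hyperplane. The hyperplane contains the commutative $n$-plane
\[
\{(\xi,s,x,y):\xi=cx_1,\ y=(-cs,0,\dots,0)\},
\]
on which $\Pi(\xi,s,x,y,t):=(s,x)$ is invertible. Its preimage is a commutative horizontal $n$-plane $\Lambda\subset G$ on which the differential of $\Pi\circ f$ is invertible.

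Invertibility is an open condition. So $\Lambda$ can be chosen from a countable family, and one $\Lambda$ works on a set of positive measure. By Fubini's theorem, some left coset of $\Lambda$ meets this set in positive $n$-dimensional measure. The coset is bilipschitz equivalent to $\R^n$. So $\Pi\circ f$ is bilipschitz on a compact subset of it which has positive measure. Composing $f$ with the inverse map, we obtain a compact set $E\subset\R^n$ of positive measure and a Lipschitz map
\[
E\to\Gamma_h,\qquad(s,x)\mapsto(h(x_1),s,x,y(s,x),t(s,x)).
\]

For two points of $E$ at distance $r$, the Lipschitz condition gives $|y'-y|\lesssim r$ and
\[
t'-t-\tfrac12(x\cdot y'-y\cdot x')-h(x_1)(s'-s)=O(r^2).
\]
In terms of $v=t-\frac12x\cdot y$, this says that $v'-v=h(x_1)(s'-s)-y\cdot(x'-x)+O(r^2)$. By Whitney's extension theorem \cite[Chapter VI]{St}, $v$ extends to a compactly supported $C^{1,1}$ function on $\R^n$ with $\partial_sv=h(x_1)$ on $E$. It remains to freeze $x_2,\dots,x_m$ at suitable values.
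\end{proof}

Use the scales \eqref{scales} with $\epsilon=1/4$.

\begin{lemma}\label{l:third}
Suppose that
\begin{equation}\label{third}
|\Delta^3_{r_j}h(x)|\ge a_jr_j\qquad\text{whenever }|\cos(\pi x/r_j)|\ge\tfrac12\text{ and }x\notin N_j,
\end{equation}
where $|N_j\cap I|\to0$ for every bounded interval $I$. Then $\Gamma_h$ is purely LI unrectifiable.
\end{lemma}

\begin{proof}
Otherwise let $v$ and a compact set $K$ be given by Proposition \ref{p:lusin}. Put $F_j=\Delta^3_{r_j}v$, with the differences taken in $x$. By Plancherel's theorem $\sum_jr_j^{-4}\|F_j\|_2^2\lesssim\|\partial_x^2v\|_2^2<\infty$. Apply Lemma \ref{l:select} with $\delta_j=r_j$.

Let $M$ be the Lipschitz constant of $\partial_sv$. Then $|\partial_sv(\sigma,x)-h(x)|\le M\dist(\sigma,K^x)$. For $(s,x)\in K_j$, integrate this over $[s,s+T_j]$ and take third differences:
\[
T_j|\Delta^3_{r_j}h(x)|\le|F_j(s+T_j,x)-F_j(s,x)|+8Mc\varrho_j^2\le(8M+1)c\,T_ja_jr_j.
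\]
If $c$ is small, it follows that $|\Delta^3_{r_j}h(x)|<a_jr_j$ on $K_j$. But the points of $K$ to which \eqref{third} applies have measure tending to $\frac23|K|$. This contradicts $\liminf|K\setminus K_j|=0$.
\end{proof}

\subsection{The construction}
Let $c_i(x)=a_ir_i\cos(\pi x/r_i)$. For $i>j$ the period of $c_i$ divides $r_j$, so $\Delta^3_{r_j}c_i=0$. Next, $\Delta^3_{r_j}c_j=-8c_j$. Finally
\[
\sum_{i<j}|\Delta^3_{r_j}c_i|\le\pi^3r_j\sum_{i<j}a_i16^{i-j}=\Big(\frac{\pi^3}{15}+o(1)\Big)a_jr_j,
\]
and $\pi^3/15<2.1$. So for large $j$, any sum $g$ of distinct functions $c_i$ which includes $c_j$ satisfies
\begin{equation}\label{third2}
|\Delta^3_{r_j}g(x)|\ge\tfrac32a_jr_j\qquad\text{if }|\cos(\pi x/r_j)|\ge\tfrac12.
\end{equation}
Lemmas \ref{l:select} and \ref{l:third} use only that $(a_j)$ is regular with $\sum a_j^{4/5}=\infty$. The choice $a_j=j^{-5/4}$ therefore proves Example \ref{ex}. To reach the optimal modulus we truncate each block.

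\begin{proof}[Proof of Theorem \ref{t:sharp}(b) for $n\ge2$]
Let $h_l=\sum_{j\in J_l}c_j$. Let $E_l$ be the closed set on which the uncentred maximal function of $h_l'$ is at most $\omega_l$. By orthogonality, the maximal theorem, \eqref{mu} and \eqref{aj},
\[
|[0,1]\setminus E_l|\lesssim\omega_l^{-2}\sum_{j\in J_l}a_j^2\to0.
\]
For large $l$ let $\tilde h_l=h_l$ on $E_l$. On each complementary interval, let $\tilde h_l$ be the cubic which matches $h_l$ and $h_l'$ at both endpoints. The endpoint derivatives and the slope of the chord are at most $\omega_l$ in absolute value. Hence $\tilde h_l\in C^{1,1}(\R)$, and
\[
|\tilde h_l|+|\tilde h_l'|\lesssim\omega_l,\qquad\|\tilde h_l''\|_\infty\lesssim\|h_l''\|_\infty\lesssim4^{2^{l+1}}.
\]
Moreover $\tilde h_l$ has period $2r_{2^l}$. Put $h=\sum_{l\ge l_0}\tilde h_l$. By Lemma \ref{l:mod}, $h'$ has modulus $\lesssim\omega$.

We verify \eqref{third} for large $j\in J_l$. The blocks after $l$ are annihilated by $\Delta_{r_j}$, by periodicity. The blocks up to $l-2$ have second derivatives $\lesssim4^{2^{l-1}}\le r_j^{-1/2}$ in total. They contribute $O(r_j^{3/2})=o(a_jr_j)$. Let $N_j$ be the set of $x$ such that $x+ir_j\notin E_{l-1}\cap E_l$ for some $i\in\{0,1,2,3\}$. Outside $N_j$, the blocks $l-1$ and $l$ contribute $\Delta^3_{r_j}(h_{l-1}+h_l)$, to which \eqref{third2} applies. Lemma \ref{l:third} completes the proof.
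\end{proof}

\section{Unrectifiable surfaces in $\He^1$}\label{s:low}

In $\He^1$, an iLG which is invariant under vertical translations is bilipschitz equivalent to $G$; see the Lipschitz flags in \cite{DFO}. So the ripples must now oscillate in $t$, and each has to follow the characteristics created by the previous ones. We keep the notation of Section \ref{ss:prelim} with $n=1$. The number $\epsilon$ in \eqref{scales} is a small absolute constant, and $\ell_j=r_j/a_j$.

\subsection{The construction}
Fix $\alpha\in C_c^\infty((0,1))$ with $\alpha=1$ on $[\frac14,\frac34]$. Fix $b\in C_c^\infty((-\frac12,\frac12))$ with $b(u)=u^2$ on $[-\frac14,\frac14]$. Choose $j_0=2^{l_0}$ so that $a_j\le1$ and $a_{j+1}\ge a_j/2$ for $j\ge j_0$. We define smooth functions $\varphi_j$ on $\R^2$, starting from $\varphi_{j_0-1}=0$. Write
\[
D_j=\partial_s+\varphi_j\partial_t,\qquad I_j=D_j\varphi_j-D_{j-1}\varphi_{j-1},\qquad\Sigma_j=\sum_{2^l\le i<j}I_i\quad(j\in J_l).
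\]

Suppose that $\varphi_{j-1}$ is known and $j\in J_l$. For $k,i\in\Z$, let $\gamma_Q$ be the solution of $\dot\gamma=\varphi_{j-1}(s,\gamma)$ with $\gamma(k\ell_j)=2ir_j^2$. It determines the \emph{$j$-cell}
\[
Q=\{(s,t):0\le\sigma\le1,\ |u|\le\tfrac12\},\qquad\sigma=\frac{s}{\ell_j}-k,\quad u=\frac{t-\gamma_Q(s)}{r_j^2}.
\]
The \emph{core} of $Q$ is the part where $\frac13\le\sigma\le\frac23$ and $|u|\le\frac18$. Call $Q$ \emph{active} if $|\Sigma_j|\le\omega_l$ on $Q$. Put
\[
\psi_j=a_jr_j\,\alpha(\sigma)\,b(u)\ \text{ on each active $j$-cell},\qquad\psi_j=0\ \text{ elsewhere},\qquad\varphi_j=\varphi_{j-1}+\psi_j.
\]

This is well defined by induction. Indeed, $|\partial_t^k\psi_i|\lesssim a_ir_i^{1-2k}$ for $k\le2$, and so
\begin{equation}\label{prev}
|\partial_t\varphi_{j-1}|\lesssim\epsilon/\ell_j,\qquad|\partial_t^2\varphi_{j-1}|\lesssim1/(\ell_jr_j^2).
\end{equation}
By Gronwall's inequality, neighbouring curves $\gamma_Q$ in the strip $k\ell_j\le s\le(k+1)\ell_j$ stay between $\frac32r_j^2$ and $3r_j^2$ apart. Thus the $j$-cells have disjoint interiors. The limit $\varphi=\lim\varphi_j$ is bounded, and
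\begin{equation}\label{next}
|\varphi-\varphi_j|\lesssim\epsilon a_jr_j.
\end{equation}
The implicit constants in \eqref{prev} and \eqref{next} are absolute.

\begin{lemma}\label{l:I}
We have $|I_j|+r_j^2|\partial_tI_j|+\ell_j|D_kI_j|\lesssim a_j^2$ for $k\ge j-1$. If $Q$ is a $j$-cell, then $\int_QI_j=0$, and $\osc_QI_i\lesssim2^{i-j}a_i^2$ for $i<j$.
\end{lemma}

\begin{proof}
We have $I_j=\partial_s\psi_j+\partial_t(\varphi_{j-1}\psi_j+\psi_j^2/2)$, which gives $\int_QI_j=0$. On an active cell put
\[
P=\ell_j\partial_t\varphi_{j-1},\qquad\bar P=\ell_jr_j^{-2}\big(\varphi_{j-1}(s,t)-\varphi_{j-1}(s,\gamma_Q(s))\big).
\]
Then $D_{j-1}\sigma=1/\ell_j$ and $D_{j-1}u=\bar P/\ell_j$, and so
\[
I_j=a_j^2\big(\alpha'b+\alpha b'\bar P+\alpha bP+\alpha^2bb'\big).
\]
By \eqref{prev}, $P$ and $\bar P$ are bounded, with $t$-derivatives $O(r_j^{-2})$. This proves the bounds on $I_j$ and $\partial_tI_j$.

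Summing the latter bound over the earlier indices gives $|\partial_t(D_{j-1}\varphi_{j-1})|\lesssim\ell_j^{-2}$. Now
\begin{align*}
D_{j-1}P&=\ell_j\big(\partial_t(D_{j-1}\varphi_{j-1})-(\partial_t\varphi_{j-1})^2\big),\\
D_{j-1}\bar P&=\ell_jr_j^{-2}\big((D_{j-1}\varphi_{j-1})(s,t)-(D_{j-1}\varphi_{j-1})(s,\gamma_Q(s))\big).
\end{align*}
Both are $O(1/\ell_j)$, so $|D_{j-1}I_j|\lesssim a_j^2/\ell_j$. The same holds for $D_k$, because $|\varphi_k-\varphi_{j-1}|\lesssim a_jr_j=r_j^2/\ell_j$.

Any two points of $Q$ are joined by two vertical segments and an arc of $\gamma_Q$, which is an integral curve of $D_{j-1}$. Hence $\osc_QI_i\lesssim a_i^2(r_j^2/r_i^2+\ell_j/\ell_i)\lesssim2^{i-j}a_i^2$.
\end{proof}

\begin{lemma}\label{l:reg}
The graph $\Gamma$ of $\varphi$ is an entire iLG and a $C^{1,\omega}_\He$-surface.
\end{lemma}

\begin{proof}
By \eqref{mu} and \eqref{aj}, $a_j^2=o(\omega_l)$ for $j\in J_l$. Since $I_j$ vanishes outside the active cells, induction shows that every sum $\sum_{2^l\le i\le j}I_i$, $j\in J_l$, is bounded by $\omega_l+Ca_{2^l}^2\lesssim\omega_l$. So $D_j\varphi_j$ converges uniformly to a bounded function $g$. By Lemma \ref{l:I}, $I_j$ has Euclidean Lipschitz constant $\lesssim r_j^{-2}$. By Lemma \ref{l:mod}, $g$ has Euclidean modulus $\lesssim\omega$.

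If smooth functions $\varphi_j$ converge locally uniformly to $\varphi$, and $D_j\varphi_j$ to $g$, then the graph of $\varphi$ is $\He$-regular and $\calD\varphi=g$ \cite[Theorem 1.3]{ASV}. As $\varphi$ is bounded, $|q-q'|\lesssim d_\varphi(q,q')$ when the right hand side is at most $1$. Thus $\Gamma$ is a $C^{1,\omega}_\He$-surface.

Finally, the bounds on $\psi_i$ and $\partial_t\psi_i$ give $|\varphi_j(s,t)-\varphi_j(s,t')|\lesssim|t-t'|^{1/2}$. Join $q$ to $q'$ by an integral curve of $D_j$ and a vertical segment. Since $|D_j\varphi_j|\lesssim1$, we get $|\varphi_j(q)-\varphi_j(q')|\lesssim d_{\varphi_j}(q,q')$. Let $j\to\infty$.
\end{proof}

\begin{lemma}\label{l:core}
Let $C_j$ be the union of the cores of the active $j$-cells. If $E\subset\R^2$ is compact and $|E|>0$, then $\liminf_j|E\cap C_j|>0$.
\end{lemma}

\begin{proof}
The $j$-cells have diameter $\lesssim\ell_j\lesssim2^{-j}$. For large $j$, the cores of all $j$-cells fill at least $1/40$ of any given square. So the lower limit of their measure in $E$ is at least $|E|/40$. It remains to show that the inactive cells cover measure $o(1)$ in a fixed square $U$.

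Let $i<j$. Apply Lemma \ref{l:I} to the $j$-cells inside $U$, and note that those meeting $\partial U$ have total area $\lesssim_U2^{-j}$. This gives $|\int_UI_iI_j|\lesssim_U2^{i-j}a_i^2a_j^2$. Hence for $j\in J_l$,
\[
\int_U\Sigma_j^2\lesssim_U\sum_{i\in J_l}a_i^4=o(\omega_l^2),
\]
by \eqref{mu} and \eqref{aj}. On a $j$-cell, $\osc\Sigma_j\lesssim a_{2^l}^2=o(\omega_l)$. So for large $j$ we have $|\Sigma_j|\ge\omega_l/2$ on every inactive cell. Now use Chebyshev's inequality.
\end{proof}

\subsection{Proof of unrectifiability}
We first bring Lipschitz maps into a normal form.

\begin{lemma}\label{l:normal}
Let $\Gamma=\Phi(G)\subset\He^1$ be an entire iLG which is not purely LI unrectifiable. Then there are a compact set $K\subset G$ and a function $\chi\colon K\to\R$ such that $(s,u)\mapsto\Phi(s,\chi(s,u))$ is Lipschitz on $K$ and its image has positive $\calH^3$ measure.
\end{lemma}

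\begin{proof}
Let $f\colon K\to\Gamma$ be Lipschitz, with $K$ compact and $\calH^3(f(K))>0$. Write $(y,u)$ for the points of $K$. Extend the $s$-coordinate of $f$ to a Lipschitz function $\mathsf s$ on $G$. The derivative $\partial_y\mathsf s$ exists almost everywhere. Null sets have null images. Let $K_0=K\cap\{\partial_y\mathsf s=0\}$. We claim that $\calH^3(f(K_0))=0$.

For fixed $u$, extend $f(\cdot,u)$ to a Lipschitz curve $(\xi,s,t)$ in $\He^1$. Then $\dot t=\xi\dot s$. Almost every $y\in K_0^u$ is a Lebesgue point of $\dot s$ with value $0$. At such a point $s(y')-s(y)=o(|y'-y|)$, and
\[
t(y')-t(y)-\xi(y)(s(y')-s(y))=\int_y^{y'}(\xi-\xi(y))\dot s=o(|y'-y|^2).
\]
As $\Gamma$ is an iLG, $d(f(y,u),f(y',u))=o(|y'-y|)$ for $y'\in K^u$.

Embed $\Gamma$ isometrically in $\ell^\infty$, and extend $f$ to a Lipschitz map $G\to\ell^\infty$. If $y$ is also a density point of $K^u$, the last estimate holds for all $y'$. By Egorov's theorem it is enough to consider a subset of $K_0$ on which it holds uniformly. Given $0<\delta<1$ and a small $\rho$, cover this subset by $O(\delta^{-2}\rho^{-3})$ rectangles of size $\rho\times(\delta\rho)^2$ which meet it. Each has an image of diameter $\lesssim\delta\rho$. Letting $\rho\to0$ shows that the image of the subset has measure $\lesssim\delta$. This proves the claim.

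Almost all of $K\setminus K_0$ is covered by countably many compact sets $P\subset K$ of the following kind. For some $c>0$, the diameter of $P$ is at most $c$, and $|\mathsf s(y,u)-\mathsf s(y',u)|\ge c|y-y'|$ whenever $(y,u)\in P$ and $|y-y'|\le c$. For two points of $P$ we then have
\[
c|y-y'|\le|\mathsf s(y,u)-\mathsf s(y',u')|+C|u-u'|^{1/2}.
\]
So $(y,u)\mapsto(\mathsf s(y,u),u)$ is bilipschitz on $P$. Choose $P$ with $\calH^3(f(P))>0$, and compose $f$ with the inverse map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}(b) for $n=1$]
By Lemma \ref{l:reg} it remains to show that $\Gamma$ is purely LI unrectifiable. Suppose that it is not, and take $K$ and $\chi$ from Lemma \ref{l:normal}.

For fixed $s$, the function $\chi(s,\cdot)$ is Lipschitz in the Euclidean sense. Using McShane's formula and a cutoff, extend $\chi$ to a Borel function on $\R^2$ which has bounded support and is uniformly Lipschitz in $u$. The map $\Psi(s,u)=(s,\chi(s,u))$ satisfies
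\begin{equation}\label{area}
|\Psi(E)|\le\int_E|\partial_u\chi|
\end{equation}
for Borel sets $E$, and $|\Psi(K)|>0$. Shrink $K$, use Egorov's theorem, and make a linear change of the variable $u$. We may then assume that $|\Psi(K)|>0$, that $1\le\partial_u\chi\le2$ on $K$, and that the difference quotients in $u$ converge uniformly on $K$.

For fixed $u$, the Lipschitz condition says that $\chi(\cdot,u)$ and $\varphi(\cdot,\chi(\cdot,u))$ form a $C^{1,1}$ Whitney jet on $K^u$. Let $v_u\colon\R\to\R$ be an extension, with $|\ddot v_u|$ bounded independently of $u$. Compare with a nearest point of $K^u$, and use that $\varphi$ is intrinsic Lipschitz. This gives a constant $M$ with
\begin{equation}\label{ode}
|\dot v_u(s)-\varphi(s,v_u(s))|\le M\dist(s,K^u),\qquad s\in\R.
\end{equation}

Put $\delta_j=r_j^2/100$ and $F_j=\Delta^2_{\delta_j}\chi$, with the differences taken in $u$. By Plancherel's theorem $\sum_jr_j^{-4}\|F_j\|_2^2\lesssim\|\partial_u\chi\|_2^2<\infty$. Apply Lemma \ref{l:select} with a small $c$. By \eqref{area} and Lemma \ref{l:core}, $\liminf_j|K\cap\Psi^{-1}(C_j)|>0$. So for arbitrarily large $j$ there is $(s,u)\in K_j$ such that $\Psi(s,u)$ lies in the core of an active $j$-cell $Q$.

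Write $v_i=v_{u+i\delta_j}$ for $i=0,1,2$, and let $\lambda=\partial_u\chi(s,u)/100\in[\frac1{100},\frac1{50}]$. At time $s$,
\begin{equation}\label{pos}
\frac{v_i-\gamma_Q}{r_j^2}=u_*+i\lambda+o(1),\qquad\text{where }|u_*|\le\tfrac18.
\end{equation}
As long as $|v_i-\gamma_Q|\le r_j^2$, the estimates \eqref{prev}, \eqref{next} and \eqref{ode} give
\[
|\dot v_i-\dot\gamma_Q|\le Ca_jr_j+M\dist(\cdot,K^{u+i\delta_j}).
\]
By Lemma \ref{l:select}(ii), the integral of the right hand side over $[s,s+T_j]$ is $O(\varrho_j^2)=o(r_j^2)$. Hence \eqref{pos} holds on all of $[s,s+T_j]$. Also $T_j=o(\ell_j)$. So the three curves stay in the part of $Q$ where $\alpha=1$ and $b$ is quadratic.

Let $\Delta^2$ denote the second difference in the index $i$. For $\sigma\in[s,s+T_j]$ we have
\[
\Delta^2\psi_j(\sigma,v_i(\sigma))=(2\lambda^2+o(1))a_jr_j.
\]
By \eqref{prev} and \eqref{next}, the second differences of $\varphi_{j-1}$ and of $\varphi-\varphi_j$ are at most $C\epsilon a_jr_j$, where $C$ is absolute. We choose $\epsilon$ so small that, for large $j$,
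\[
\Delta^2\varphi(\sigma,v_i(\sigma))\ge10^{-4}a_jr_j.
\]
Integrate over $[s,s+T_j]$, using \eqref{ode} and Lemma \ref{l:select}(i)--(iii):
\[
c\varrho_j^2\ge F_j(s+T_j,u)-F_j(s,u)=\int_s^{s+T_j}\Delta^2\dot v_i\ge(10^{-4}-4Mc)\varrho_j^2.
\]
This is false if $c$ is small.
\end{proof}

\begin{remark}
It is also proved in \cite{DFO} that the graph in $\He^1$ of a compactly supported intrinsic Lipschitz function is bilipschitz rectifiable if the function is H\"older continuous in $t$ with exponent above $1/2$. Theorem \ref{t:crit}, applied with $\mu_j=j^{-\theta}$ as in Section \ref{s:pos}, shows that
\[
|\varphi(s,t+r^2)-\varphi(s,t)|\lesssim r\log(2+1/r)^{-\theta}
\]
is enough when $\theta>5/4$. The purely LI unrectifiable entire graph built above for $\omega(r)=\log(2+1/r)^{-2}$ satisfies this bound with $\theta=5/4$.
\end{remark}

\appendix

\section{Compositions of contact maps}\label{a:comp}

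The proof of Lemma \ref{l:comp} imitates that of Kolmogorov's maximal inequality, with a smooth weight in place of the stopping time. Here $r_j=2^{-j}$, and matrices carry the Hilbert--Schmidt norm.

\begin{proof}[Proof of Lemma \ref{l:comp}]
Put $M_j=Dh_j=(Dg_j\circ h_{j-1})M_{j-1}$. At a point where $|M_i-I|\le1/5$ for all $i<j$, the chain rule and \eqref{step} give
\[
|\partial M_i|\le(1+\varepsilon_0)|\partial M_{i-1}|+Cr_i^{-\kappa}\,\eta_i\circ h_{i-1},\qquad j_0<i\le j.
\]
By iteration, at such a point
\begin{equation}\label{second}
r_j^\kappa\sum_{i\le j}|\partial M_i|\lesssim\sum_{j_0<i\le j}(2/3)^{j-i}\,\eta_i\circ h_{i-1}.
\end{equation}

We first bound $|E|$. Let $\Xi$ be a smooth function on matrices with values in $[0,1]$, such that $\Xi(M)=1$ for $|M-I|\le1/20$, and $\Xi(M)=0$ for $|M-I|\ge1/10$. Put
\[
W_j=\prod_{j_0\le i\le j}\Xi(M_i),\qquad\mathcal E_j=\int_NW_j|M_j-I|^2,\qquad\tilde\eta_j=(\eta_j\circ h_{j-1})\mathbf 1_{\{W_{j-1}>0\}}.
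\]
The Jacobian of $h_{j-1}$ is comparable to $1$ on $\{W_{j-1}>0\}$, so $\|\tilde\eta_j\|_2\lesssim\|\eta_j\|_2$. On this set $R_j:=\pr\circ h_j-\pr\circ h_{j-1}$ satisfies $|R_j|\le r_j^\kappa\tilde\eta_j$ and $|\partial R_j|\lesssim\tilde\eta_j$. Since $\partial R_j=M_j-M_{j-1}$,
\[
\int W_{j-1}|M_j-I|^2=\mathcal E_{j-1}+2\int W_{j-1}\langle M_{j-1}-I,\partial R_j\rangle+\int W_{j-1}|\partial R_j|^2.
\]
Integrate by parts in the middle term. The derivative of $W_{j-1}(M_{j-1}-I)$ vanishes where $W_{j-1}=0$. Elsewhere it is $\lesssim\sum_{i<j}|\partial M_i|$. By \eqref{second},
\[
\int W_{j-1}|M_j-I|^2\le\mathcal E_{j-1}+C\sum_{j_0<i\le j}(2/3)^{j-i}\|\eta_i\|_2\|\eta_j\|_2.
\]
On the other hand $|M_j-I|\ge1/20$ wherever $W_j\ne W_{j-1}$. So the left hand side is at least $\mathcal E_j+\frac1{400}\int(W_{j-1}-W_j)$. Summing over $j$ gives $\int(1-W_j)\lesssim\sum_i\|\eta_i\|_2^2$. The set $E$ is contained in the increasing union of the sets $\{W_j=0\}$, and the bound on $|E|$ follows.

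Now let $u\notin E$. We claim that $|M_j-I|\le1/5$ on the closed ball $\bar B(u,r_j)$ for every $j$. If this holds for all $i<j$, then \eqref{second} gives $|\partial M_j|\lesssim\varepsilon_0r_j^{-\kappa}$ on $\bar B(u,r_j)$. Integrating along geodesics from $u$, we get $|M_j-M_j(u)|\lesssim\varepsilon_0$ there. This proves the claim if $\varepsilon_0$ is small. It follows that
\begin{equation}\label{local}
\tfrac45d(u,u')\le d(h_j(u),h_j(u'))\le\tfrac65d(u,u')\qquad\text{if }d(u,u')\le r_j.
\end{equation}
For the lower bound, pull back a geodesic from $h_j(u)$ to $h_j(u')$. Then consider only its part up to the first time that it reaches distance $d(u,u')$ from $u$.

Finally let $k\ge j_0$ and $u'\in N$. Let $j$ be the largest index in $[j_0,k]$ with $d(u,u')\le r_j$, and let $j=j_0$ if there is none. The inequalities in \eqref{local} hold for this $j$, since $h_{j_0}=\mathrm{id}$. If $j<k$, then $d(u,u')>r_{j+1}$. So the distance between $h_k$ and $h_j$ is everywhere at most $\varepsilon_0^{1/2}r_j\le2\varepsilon_0^{1/2}d(u,u')$. This proves the lemma for small $\varepsilon_0$.
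\end{proof}

\section{Flatness of the vertical slices in $\He^1$}\label{a:vert}

Let $\Gamma=\Phi(G)\subset\He^1$ be an entire $L$-iLG. Define
\[
\beta_\Gamma(p,r)=\inf_P\,r^{-4}\int_{\Gamma\cap B(p,r)}\dist(\cdot,P)\,d\calH^3,
\]
where $P$ runs over the planes parallel to the $t$-axis. Chousionis, Li and Young \cite[Theorem 1.3]{CLY} proved that
\begin{equation}\label{SGL}
\int_{\Gamma\cap B(p,R)}\int_0^R\beta_\Gamma(p',r)^4\,\frac{dr}r\,d\calH^3(p')\lesssim_LR^3,\qquad p\in\Gamma,\ R>0.
\end{equation}
We pass from this to slices by a telescoping argument of the kind used in \cite{Do}.

\begin{proof}[Proof of Lemma \ref{l:CLY}]
Constants may depend on $L$. For $q=(s,t)$, the set $V(q,r)$ has area $\sim r^3$. It lies over $[s-r,s+r]$, and its vertical sections have length $\lesssim r^2$. So every affine function $A$ of the variable $s$ satisfies
\begin{equation}\label{aff}
\sup_{[s-r,s+r]}|A|\lesssim\fint_{V(q,r)}|A|.
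\end{equation}
Let $\tilde\beta(q,r)=r^{-1}\min_A\fint_{V(q,r)}|\varphi-A|\lesssim1$, and let $A_{q,r}$ be a minimiser.

We have $\tilde\beta(q,r)\lesssim\beta_\Gamma(\Phi(q),r)$. To see this, write $P=\{\lambda\xi+\lambda's=a\}$ with $\lambda^2+\lambda'^2=1$, so that the distance to $P$ is $|\lambda\xi+\lambda's-a|$. If $|\lambda|$ is bounded from below, this is comparable on $\Gamma$ to $|\varphi-A|$ for an affine $A$. If $|\lambda|$ is small, its mean over $\Gamma\cap B(\Phi(q),r)$ is $\gtrsim r$, by \eqref{aff} and $\osc_{V(q,r)}\varphi\le2r$.

By \eqref{aff}, $|A_{q,r}(s)-A_{q,r/2}(s)|\lesssim r\tilde\beta(q,r)$, and $A_{q,r}(s)\to\varphi(q)$ as $r\to0$. Therefore
\[
|\varphi(q)-A_{q,r}(s)|\lesssim r\beta^*(q,r),\qquad\beta^*(q,r):=\sum_{k\ge0}2^{-k}\tilde\beta(q,2^{-k}r).
\]
If $q'=(s,t')$ and $|t-t'|\le r^2$, then $V(q',r)\subset V(q,Cr)$. So \eqref{aff} also gives $|A_{q',r}(s)-A_{q,Cr}(s)|\lesssim r\tilde\beta(q,Cr)$. Using the constant $A_{q,Cr}(s)$ in the definition of $\beta_j$, with $r=2^{-j}$, we obtain
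\[
\beta_j(q)\lesssim\tilde\beta(q,Cr)+\fint_{|t'-t|\le r^2}\beta^*((s,t'),r)\,dt'.
\]
Take fourth powers, integrate over $q\in V(q_0,R)$, and sum over $2^{-j}\le R$. Note that $\tilde\beta(q,r)\lesssim\tilde\beta(q,r')$ for $r\le r'\le2r$. By the inequalities of Jensen and Minkowski, the result is bounded by a constant times the left hand side of \eqref{SGL} for the ball $B(\Phi(q_0),C'R)$.
\end{proof}

\end{document}
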